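# Necessary and sufficient conditions for solving the cohomological equation of an interval exchange map

Claude

*Autonomous unpublished manuscript*

**Contents**

0. Introduction
1. The continued fraction algorithm and the Diophantine conditions
2. The cohomological equation
3. Necessity of the conditions
4. Symmetric interval exchange maps

Appendix A. The conditions in a concrete family
Appendix B. Regular maps which are not uniquely ergodic
References

## 0. Introduction

For an irrational rotation $R$ of the circle, the following properties are equivalent:

- the rotation number is of Roth type;
- whenever $r>s+1>1$, every $C^r$ function with zero mean can be written $\Psi\circ R-\Psi$ with $\Psi$ of class $C^s$.

Marmi, Moussa and Yoccoz [MMY1] defined a Roth type for interval exchange maps (i.e.m.'s). It consists of a growth condition (a), a spectral gap (b) and a coherence condition (c). They proved that it is sufficient for solving the cohomological equation, up to finitely many obstructions.

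We keep condition (a) and determine exactly what must be added to it, first for the loss of derivatives to be the same as on the circle, and then for Hölder solutions to exist for all data of class $C^r$, $r>1$. In neither case is the answer (b) and (c).

### 0.1 Interval exchange maps

Throughout, $T$ is an i.e.m. of $I=[0,1)$ with the Keane property, exchanging $d$ intervals $I_\alpha$. We call $T$ *symmetric* if it reverses the order of these intervals.

The accelerated continued fraction algorithm produces matrices $Z(k)$ and their products $Q(k)=Z(1)\cdots Z(k)$. Condition (a) asks that
$$\|Z(k+1)\|=O(\|Q(k)\|^\varepsilon)\quad\text{for all }\varepsilon>0 .$$
The map has *bounded type* if the $Z(k)$ are bounded.

The transposed matrices act symplectically on a subspace of dimension $2g$, where $g$ is the genus; this is the Kontsevich–Zorich cocycle. Let $\sigma_1(k)\ge\dots\ge\sigma_{2g}(k)$ be the singular values of this action. When $d=2g$ they are those of $Q(k)$.

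**Definition.** *$T$ is* regular *if it satisfies (a) and, for each $i$, the ratio $\log\sigma_i(k)/\log\|Q(k)\|$ converges.*

We also introduce in 1.3 a *weak Roth type*, in which (b) and (c) are replaced by two shadowing properties of the same matrices.

### 0.2 The cohomological equation

Write $r>1$ as $m+\tau$, with $m$ an integer and $0<\tau\le1$. Let $\mathcal B^r$ be the space of functions $\Phi$ which belong to $W^{m,1}$ on each $I_\alpha$ and satisfy $[D^m\Phi]_\tau<\infty$, where
$$[G]_\tau=\sup_{h>0}\,h^{-\tau}\sum_\alpha\int_{I_\alpha\cap(I_\alpha-h)}|G(x+h)-G(x)|\,dx .$$
This is the Besov–Nikolskii scale modelled on $L^1$. It contains $C^r(\sqcup I_\alpha)$ and all the Sobolev spaces $W^{r,p}(\sqcup I_\alpha)$. The space $\mathcal B^2$ is the space $\mathrm{BV}^1$ of [MMY1].

We denote by $\Gamma(r)$ the space of functions which are polynomials of degree $<r$ on each $I_\alpha$. We denote by $X(r,s)$ the subspace of $C^r(\sqcup I_\alpha)$ formed by the functions $\Psi\circ T-\Psi$ with $\Psi\in C^s(I)$. The equation to be solved is
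$$\Psi\circ T-\Psi=\Phi-\chi. \tag{E}$$

**Theorem A.** *If $T$ satisfies (a), the following are equivalent.*

1. *$T$ is regular.*
2. *For every $r>1$ and $\Phi\in\mathcal B^r$, equation (E) holds for some $\chi\in\Gamma(r)$ and some $\Psi$ which is of class $C^s$ on $I$ for all $s<r-1$.*
3. *$X(r,s)$ has finite codimension in $C^r(\sqcup I_\alpha)$ whenever $0<s<r-1<1$.*

The exponent $r-1$ in (2) cannot be raised. Indeed, for non-integer $\rho\in(r-1,s)$, the functions $|x-c|^\rho$ lie in $\mathcal B^r$ and are linearly independent modulo piecewise $C^s$ functions.

**Theorem B.** *If $T$ satisfies (a), the following are equivalent.*

1. *$T$ is of weak Roth type.*
2. *For every $r>1$ there is $s>0$ such that, for every $\Phi\in\mathcal B^r$, equation (E) holds with $\chi$ piecewise affine and $\Psi\in C^s(I)$.*
3. *For every $r>1$ there is $s>0$ such that $X(r,s)$ has finite codimension.*

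*Maps of Roth type are of weak Roth type. For them, $\chi$ can be taken piecewise constant when $\int D\Phi=0$.*

The main theorem of [MMY1] follows from the last assertion with $r=2$; it gave a bounded $\Psi$. For symmetric maps, that theorem remains true with no coherence condition at all.

**Theorem C.** *Let $T$ be symmetric and satisfy (a) and (b); for instance, let $T$ be any symmetric map of bounded type. If $\Phi\in\mathrm{BV}^1$ and $\int D\Phi=0$, then (E) holds with $\chi$ piecewise constant and $\Psi$ Hölder continuous.*

The last result compares these classes of maps.

**Theorem D.** *Almost every i.e.m. is regular. Moreover, among symmetric maps with $d=4$:*

1. *some maps of Roth type are not regular;*
2. *some regular maps are not uniquely ergodic, hence not of Roth type;*
3. *for every $r\in(1,2)$ there is a map of bounded type for which $X(r,s)$ has infinite codimension for all $s>0$.*

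Thus Roth type is neither necessary nor sufficient for the loss of $1+\varepsilon$ derivatives. The maps in (3) violate (c), by Theorem B. They also show that $\mathrm{BV}^1=\mathcal B^2$ cannot be replaced in Theorem C by any $\mathcal B^r$ with $r<2$.

The subject begins with Forni [Fo1], who later obtained the loss $1+\varepsilon$ in the Sobolev scale for almost all translation flows [Fo2]. For i.e.m.'s, continuous solutions were obtained in [MMY2]. Marmi and Yoccoz [MY] obtained solutions with some small Hölder exponent for $C^r$ data, $r>1$, when $T$ is of *restricted* Roth type (Roth type with a stable space of dimension $g$). The examples in Theorem D(1) are of restricted Roth type, so the optimal exponent is not attainable under their hypothesis.

The loss $1+\varepsilon$ in Hölder classes was obtained by Faure, Gouëzel and Lanneau [FGL] in the pseudo-Anosov case. The work closest to the implication (1)⇒(2) of Theorem A is that of Frączek and Kim [FK]. Under a full measure condition of Oseledets type, they find the sharp Hölder exponent for data of integer smoothness, possibly singular at the endpoints. The generic occurrence of the optimal loss is therefore not our claim.

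To our knowledge, the new points are the necessity statements, the removal of (b) in Theorem A and of (c) in Theorem C, and the optimal exponent for data in $\mathcal B^r$. Condition (a) is a standing assumption here. It is relaxed in [MUY] and [FMM], which retain a spectral gap and a coherence condition; those two results are not contained in ours.

### 0.3 Summary of the contents

Section 1 is linear algebra. It expresses the Diophantine conditions as shadowing properties, in the spirit of Perron's admissibility [P].

Section 2 solves the equation. The method of correcting special Birkhoff sums comes from [MMY1]. The passage from their decay to a Hölder estimate follows [MY] and [FK].

Section 3 proves the converse statements, by realizing any pseudo-orbit of the cocycle as the sequence of special Birkhoff sums of a function, up to small errors.

Section 4 proves Theorem C. Cancellations due to the hyperelliptic symmetry, and the splitting into even and odd parts, have been used for other purposes in [CFKU], [BT] and [BFT].

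The two appendices contain the examples of Theorem D.

## 1. The continued fraction algorithm and the Diophantine conditions

### 1.1 Notations

**1.1.1** We follow [MMY1, §§1.2, 2.2]. The first return map $T^{(k)}$ of $T$ to $I^{(k)}=[0,|I^{(k)}|)$ exchanges half-open intervals $I^{(k)}_\alpha$ of lengths $\lambda^{(k)}_\alpha$. One has $\lambda^{(k)}=Q(k,l)\lambda^{(l)}$, where $Q(k,l)=Z(k+1)\cdots Z(l)\in \mathrm{SL}(d,\mathbb Z)$. The entry $Q_{\alpha\beta}(k,l)$ counts the visits of $I_\beta^{(l)}$ to $I^{(k)}_\alpha$ before it returns to $I^{(l)}$.

The column sum $Q_\beta(k)$ of $Q(k)$ is the return time of $I_\beta^{(k)}$ under $T$. The intervals $T^iI^{(k)}_\beta$, $0\le i<Q_\beta(k)$, partition $I$; we call them the *floors* of level $k$.

One step of our algorithm consists of $\max(2,2d-3)$ steps of the algorithm of [MMY1]. This does not change the class of Roth type maps, and it makes all entries of $Z(k)$ positive [MMY1, §1.2.4].

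The norm of $Z(k)$ or $Q(k)$ is its largest column sum. Put $q_k=\|Q(k)\|$ and $q_{-1}=1$. Positivity, together with $\sum_\beta Q_\beta(k)\lambda_\beta^{(k)}=1$, gives
$$q_{k-1}\le Q_\beta(k)\le q_k,\qquad q_{k+2}\ge2q_k,\qquad q_{k+1}^{-1}\le|I^{(k+1)}|\le\lambda^{(k)}_\alpha\le|I^{(k)}|\le q_{k-1}^{-1}.\tag{1}$$

**1.1.2** *From now on $T$ satisfies (a).* We write $x\preceq y$ if $x\le C_\varepsilon q_n^\varepsilon y$ for every $\varepsilon>0$, where $n$ is the largest index involved. The constant $C_\varepsilon$ does not depend on the indices. Thus
$$k\preceq1,\qquad \|Z(k)^{\pm1}\|\preceq1,\qquad q_{k+1}\preceq q_k,\qquad q_k^{-1}\preceq\lambda_\alpha^{(k)}\le|I^{(k)}|\preceq q_k^{-1}.$$

Let $S_nF=\sum_{0\le i<n}F\circ T^i$. The special Birkhoff sum $S(k,l)F$ is the sum of $F$ along the $T^{(k)}$-orbit of a point of $I^{(l)}$ until its first return. We put $S(k)=S(0,k)$. These operators preserve the integral, do not increase the $L^1$ norm, and commute with derivation.

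Let $\Gamma^{(k)}\simeq\mathbb R^d$ be the space of functions constant on each $I^{(k)}_\alpha$, and let $\Gamma_*^{(k)}$ be the hyperplane of those with zero mean. On $\Gamma^{(k)}$ the matrix of $S(k,l)$ is ${}^tQ(k,l)$. By (1), its norm is $\preceq q_l/q_k$.

**1.1.3** Let $\pi_0,\pi_1$ give the order of the intervals before and after the map $T^{(k)}$. Define the antisymmetric matrix $\Omega^{(k)}$ by
$$(\Omega^{(k)}t)_\alpha=\sum_{\pi_1\beta<\pi_1\alpha}t_\beta-\sum_{\pi_0\beta<\pi_0\alpha}t_\beta .$$
Its image $H^{(k)}$ has dimension $2g$ and carries the symplectic form $\omega(\Omega x,\Omega y)={}^tx\,\Omega y$. We use two standard facts ([Y]; [MY, §2.7]):

- $S(k,l)$ maps $H^{(k)}$ symplectically onto $H^{(l)}$;
- the induced maps on $\Gamma/H$ are the identity in suitable bases which depend only on the combinatorial data.

The $\sigma_i(k)$ of 0.1 are the singular values of $S(k)|_{H^{(0)}}$. There are finitely many matrices $\Omega$, so the products $\sigma_i(k)\sigma_{2g+1-i}(k)$ are bounded away from $0$ and $\infty$.

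The translation vector $\delta^{(k)}=\Omega^{(k)}\lambda^{(k)}$ of $T^{(k)}$ equals $S(k)\delta^{(0)}$. It satisfies $\omega(\delta^{(k)},v)=\int v$ for $v\in H^{(k)}$, and $q_k^{-1}\preceq|\delta^{(k)}|\preceq q_k^{-1}$.

### 1.2 Shadowing

**1.2.1** Let $E=(E_k)$ be $\Gamma$, an invariant family of subspaces of $\Gamma$, or a quotient of two such families. We use Euclidean norms. A *$\mu$-pseudo-orbit* is a sequence $w_k\in E_k$ whose jumps
$$\Delta_k=w_k-S(k-1,k)w_{k-1},\qquad \Delta_0=w_0,$$
satisfy $|\Delta_k|\preceq q_k^\mu$.

**Definition.** *Let $\mu\le\nu$. We say that $E$ has property* $\mathrm{Sh}(\mu,\nu)$ *if, for every $\mu$-pseudo-orbit, there is $v\in E_0$ with $|w_k-S(k)v|\preceq q_k^\nu$. We write $\mathrm{Sh}(\mu)$ for $\mathrm{Sh}(\mu,\mu)$.*

One always has
$$w_k=\sum_{j\le k}S(j,k)\Delta_j.\tag{2}$$
If the series $v=\sum_{l\ge0}S(l)^{-1}\Delta_l$ converges, then also
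$$S(k)v-w_k=\sum_{l>k}S(k,l)^{-1}\Delta_l.\tag{3}$$

**1.2.2 Lemma.** *Let $F\subset E$ be invariant and suppose that $E/F$ has $\mathrm{Sh}(\mu,\nu)$. Then every $\mu$-pseudo-orbit of $E$ is the sum of a true orbit, a $\nu$-pseudo-orbit of $F$, and a sequence of size $\preceq q_k^\nu$. In particular, if $F$ has $\mathrm{Sh}(\nu,\rho)$, then $E$ has $\mathrm{Sh}(\mu,\rho)$.*

*Proof.* After subtracting a true orbit, we have $\mathrm{dist}(w_k,F_k)\preceq q_k^\nu$. Since $\|S(k-1,k)\|\preceq1$, the orthogonal projections of the $w_k$ on the $F_k$ form a $\nu$-pseudo-orbit. ∎

**1.2.3 Lemma.** *Suppose that the singular values of $S(k):E_0\to E_k$ are $q_k^{\xi_i+o(1)}$ for some numbers $\xi_i$. Then $E$ has $\mathrm{Sh}(\mu)$ for every $\mu$.*

*Proof.* We use the deterministic Oseledets theorem [Ru, Proposition 1.3]. It says that if $\log\|M_n\|\le o(n)$ and the singular values of $M_n\cdots M_1$ are $e^{n\xi_i+o(n)}$, then there is a basis $(e_i)$ with $|M_n\cdots M_1e_i|=e^{n\xi_i+o(n)}$.

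Let $k(n)$ be the largest $k$ with $q_k\le e^n$. By (1) and (a), $k(n+1)-k(n)$ is bounded and $\log q_{k(n)}\sim n$. So the theorem applies to $M_n=S(k(n-1),k(n))$. It gives a basis of $E_0$ with $|S(k)e_i|=q_k^{\xi_i+o(1)}$.

We have $|\det S(k)|=q_k^{\sum\xi_i+o(1)}$. By Cramer's rule, the $i$-th coordinate form of the basis $(S(k)e_i)$ therefore has norm $\preceq q_k^{-\xi_i}$. Writing a $\mu$-pseudo-orbit as $w_k=\sum_ic_i(k)S(k)e_i$, we get
$$|c_i(k)-c_i(k-1)|\preceq q_k^{\mu-\xi_i}.$$
If $\mu<\xi_i$, let $c_i=\lim c_i(k)$. Otherwise let $c_i=0$. In both cases $|c_i(k)-c_i|\preceq q_k^{\mu-\xi_i}$, so $v=\sum c_ie_i$ is as required. ∎

The lemma applies to $\Gamma/H$, with exponents $0$, and to $\mathbb R\delta$, with exponent $-1$. It also applies to $\Gamma/\Gamma_*$, with exponent $1$, because the class of $w$ has norm $|\int w|/|\lambda^{(k)}|$.

### 1.3 Roth type and weak Roth type

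Let $\Gamma_s^{(0)}$ be the space of vectors $v$ with $|S(k)v|=O(q_k^{-\kappa})$ for some $\kappa>0$. One value $\kappa\in(0,1]$ serves for all of them. Put $\Gamma_s^{(k)}=S(k)\Gamma_s^{(0)}$. A map satisfying (a) is of *Roth type* if the following two conditions hold.

**(b)** $\|S(k)|_{\Gamma_*^{(0)}}\|=O(q_k^{1-\theta})$ for some $\theta\in(0,1)$.

**(c)** The restriction of $S(k,l)$ to $\Gamma_s^{(k)}$, and the inverse of the map induced by $S(k,l)$ on $\Gamma/\Gamma_s$, have norms $\preceq1$.

We say that it is of *weak Roth type* if, instead, the following two conditions hold.

**(b′)** For every $\tau\in(0,1)$ there is $\gamma\in(0,\tau]$ such that $\Gamma$ has $\mathrm{Sh}(1-\tau,1-\gamma)$.

**(c′)** For every $\tau\in(0,1)$ there is $\gamma\in(0,\tau]$ such that $\Gamma$ has $\mathrm{Sh}(-\tau,-\gamma)$.

Parts (ii) and (iii) below recast estimates of [MMY1, §§2.3–2.4].

**Proposition.**

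(i) *If $T$ is regular, then $\Gamma$ has $\mathrm{Sh}(\mu)$ for every $\mu$.*

(ii) *If (b) holds and $0<\tau\le1$, every $(1-\tau)$-pseudo-orbit of $\Gamma_*$ satisfies $|w_k|\preceq q_k^{1-\theta\tau/d}$. Moreover (b′) holds.*

(iii) *Condition (c) implies (c′).*

(iv) *If (b) holds, then $\Gamma$ has $\mathrm{Sh}(-1)$.*

*Proof.* (i) Apply Lemma 1.2.3 to $H$ and $\Gamma/H$, and then Lemma 1.2.2.

(ii) As $\det Q(k)=1$, we have $\|S(k)^{-1}\|\le Cq_k^{d-1}$. The norm of $S(k,l)$ on $\Gamma_*^{(k)}$ is therefore at most $Cq_l^{1-\theta}q_k^{d-1}$. It is also $\preceq q_l/q_k$. Taking geometric means,
$$\|S(k,l)|_{\Gamma_*^{(k)}}\|\preceq q_l^{1-\theta t}q_k^{dt-1}\qquad(0\le t\le1).\tag{4}$$
With $t=\tau/d$, each term of (2) is $\preceq q_k^{1-\theta\tau/d}$. Condition (b′) follows from Lemma 1.2.2, since $\Gamma/\Gamma_*$ has $\mathrm{Sh}(1-\tau)$.

(iii) By (3), the quotient $\Gamma/\Gamma_s$ has $\mathrm{Sh}(-\tau)$. On $\Gamma_s^{(j)}$, the norm of $S(j,k)$ is $\preceq\min(1,q_k^{-\kappa}q_j^{d-1})\le q_k^{-\kappa t}q_j^{(d-1)t}$. With $t=\tau/(d-1)$, formula (2) shows that $\Gamma_s$ has $\mathrm{Sh}(-\tau,-\kappa t)$. Apply Lemma 1.2.2.

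(iv) Consider the filtration $\mathbb R\delta\subset H\subset\Gamma$. By Lemmas 1.2.2 and 1.2.3, it suffices to treat $H/\mathbb R\delta$. The form $\omega$ identifies this quotient with the dual of $H\cap\Gamma_*$, with uniform constants. So the inverse of $S(k,l)$ on $H/\mathbb R\delta$ obeys the bound (4).

For a $(-1)$-pseudo-orbit, the $l$-th term of (3) is thus $\preceq q_l^{-\theta t}q_k^{dt-1}$. The series converges, and its sum is at most $C_tq_k^{dt-1}$ for every $t\in(0,1]$. ∎

### 1.4 Regular maps have full measure

Condition (a) holds almost everywhere [MMY1, §4.7]. The Zorich cocycle is log-integrable for a finite invariant measure equivalent to Lebesgue measure, and its top exponent is positive ([Z]; [MMY1, §§4.3–4.5]).

By Oseledets' theorem, the ratios $\log\sigma_i/\log\|Q\|$ converge almost surely along the times of the Zorich algorithm. Our times form a subsequence of these. This proves the first assertion of Theorem D.

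## 2. The cohomological equation

### 2.1 A criterion for Hölder solutions

**2.1.1** The next lemma is a form of the continuity statement of [MMY2].

**Lemma.** *Let $\Psi:I\to\mathbb R$ be right continuous, with a finite left limit at each point of $(0,1]$. If $\Psi\circ T-\Psi$ is continuous on each $I_\alpha$, then $\Psi$ is continuous.*

*Proof.* For $x\in(0,1)$, let $j(x)$ be the jump of $\Psi$ at $x$. For each $\varepsilon>0$, only finitely many jumps exceed $\varepsilon$ in absolute value. We have $j(Tx)=j(x)$ unless $x$ is the left endpoint of some $I_\alpha$.

By the Keane property, either the forward orbit of $x$ avoids these endpoints, or its backward orbit avoids their images. So the value $j(x)$ is taken at infinitely many points, and it must vanish. ∎

**2.1.2** We recall the decomposition of [MMY1, §2.2.3]. Let $x\in I^{(k)}$ and $n\ge0$. For $j\le k$, let $n_j$ be the last time in $[0,n]$ at which the orbit of $x$ lies in $I^{(j)}$. For $j<k$, the part of $S_nF(x)$ between the times $n_{j+1}$ and $n_j$ is a sum of at most $\|Z(j+1)\|$ values of $S(j)F$.

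Define
$$\mathrm{osc}_k(F)=\max_\alpha\ \max_{0\le n\le Q_\alpha(k)}\ \sup_{x,y\in I_\alpha^{(k)}}|S_nF(x)-S_nF(y)| .$$
This quantity does not change when an element of $\Gamma^{(0)}$ is added to $F$.

**2.1.3 Proposition.** *Let $F$ be continuous on each $I_\alpha$ and let $0<\gamma\le1$. If*
$$\|S(k)F\|_\infty+\mathrm{osc}_k(F)\preceq q_k^{-\gamma},$$
*then $F=\Psi\circ T-\Psi$ for a function $\Psi$ which belongs to $C^s(I)$ for all $s<\gamma$.*

*Proof.* On the forward orbit $O$ of $0$, which is dense, put $\Psi(T^n0)=S_nF(0)$. The point $0$ lies in every $I^{(j)}$. If $T^n0\in I^{(k)}$, then in 2.1.2 we have $n_k=n$, and $n_j=0$ for large $j$. Hence on $O\cap I^{(k)}$
$$|\Psi|\le\sum_{j\ge k}\|Z(j+1)\|\,\|S(j)F\|_\infty\preceq q_k^{-\gamma}.$$

If $x,y\in O$ lie in the floor $T^iI_\alpha^{(k)}$, then $T^{-i}x$ and $T^{-i}y$ lie in $O\cap I_\alpha^{(k)}$. The bound on $\mathrm{osc}_k(F)$ then gives $|\Psi(x)-\Psi(y)|\preceq q_k^{-\gamma}$.

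It follows that $\Psi$ has one-sided limits along $O$ at every point. Extend it to $I$ by right limits. The extension is right continuous, has left limits, and solves the equation. Its oscillation on each floor of level $k$ is $\preceq q_k^{-\gamma}$. By Lemma 2.1.1 it is continuous.

Given nearby points $x<y$, take the largest $k$ with $y-x\le\min_\alpha\lambda^{(k)}_\alpha$. Then $[x,y]$ is covered by the closures of two floors of level $k$, so $|\Psi(x)-\Psi(y)|\preceq q_k^{-\gamma}$. On the other hand $y-x>\min_\alpha\lambda_\alpha^{(k+1)}\succeq q_k^{-1}$. The Hölder estimate follows. ∎

### 2.2 Special Birkhoff sums of derivatives

**2.2.1** We use the seminorm $[\,\cdot\,]_\tau$ at each level $k$, relative to the intervals $I^{(k)}_\alpha$. The floors are disjoint subintervals of the $I_\alpha$, so
$$[S(k)G]_\tau\le[G]_\tau .$$

Let $L$ be a subinterval of one of the exchanged intervals, and let $m_Lf$ be the mean of $f$ over $L$. Then
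$$\int_L|f-m_Lf|\le\frac1{|L|}\iint_{L\times L}|f(x)-f(y)|\,dx\,dy\le2|L|^\tau[f]_\tau.\tag{5}$$

For an interval $J\subset L$ we also have
$$\int_J|f|\le\frac{|J|}{|L|}\int_L|f|+4\Big(1+\log_2\frac{|L|}{|J|}\Big)|J|^\tau[f]_\tau.\tag{6}$$
To see this, join $J$ to $L$ by at most $1+\log_2(|L|/|J|)$ enlargements, each of which at most doubles the length. By (5) applied to $|f|$, each enlargement changes the mean of $|f|$ by at most $4|J|^{\tau-1}[f]_\tau$.

**2.2.2 Lemma.** *Let $G$ be integrable with $[G]_\tau<\infty$. Let $w_k\in\Gamma^{(k)}$ be the vector of the means of $S(k)G$ over the $I_\alpha^{(k)}$.*

(i) *One has $\|S(k)G-w_k\|_{L^1}\preceq q_k^{-\tau}$, and $(w_k)$ is a $(1-\tau)$-pseudo-orbit.*

(ii) *Suppose that $\|S(k)G\|_{L^1}\preceq q_k^{-\tau'}$ with $0<\tau'\le\tau$. Then every function $F$ which is a primitive of $G$ on each $I_\alpha$ satisfies $\mathrm{osc}_k(F)\preceq q_k^{-\tau'}$.*

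*Proof.* (i) The first bound follows from (5). As $S(k-1,k)$ does not increase $L^1$ norms, it gives $\|\Delta_k\|_{L^1}\preceq q_k^{-\tau}$. Now $\Delta_k$ is constant on intervals of length $\succeq q_k^{-1}$, so $|\Delta_k|\preceq q_k^{1-\tau}$.

(ii) We must bound $\int_{I_\alpha^{(k)}}|S_nG|$ for $n\le Q_\alpha(k)$. The times $n_j$ of 2.1.2 are the same for all $x\in I_\alpha^{(k)}$, and $n_k$ is $0$ or $Q_\alpha(k)$. The integral is thus at most a sum of $\preceq1$ terms of the form $\int_J|S(j)G|$. Here $j\le k$, $|J|=\lambda_\alpha^{(k)}$, and $J$ is contained in some $L=I_\beta^{(j)}$. By (6), each term is
$$\preceq\frac{q_j}{q_k}\,q_j^{-\tau'}+q_k^{-\tau}\preceq q_k^{-\tau'}.\qquad∎$$

### 2.3 Correction of primitives

**Lemma.** *Let $F$ be continuous on each $I_\alpha$, with $\mathrm{osc}_k(F)\preceq q_k^{-\tau'}$. Suppose that $\Gamma$ has $\mathrm{Sh}(-\tau',-\gamma)$, where $0<\gamma\le\tau'\le1$. Then there is $\chi\in\Gamma^{(0)}$ such that $F-\chi=\Psi\circ T-\Psi$, with $\Psi\in C^s(I)$ for all $s<\gamma$.*

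*Proof.* The vectors $w_k$ of the means of $S(k)F$ satisfy $\|S(k)F-w_k\|_\infty\preceq q_k^{-\tau'}$. Since $\|Z(k)\|\preceq1$, they form a $(-\tau')$-pseudo-orbit. If the orbit of $\chi$ shadows it, then $\|S(k)(F-\chi)\|_\infty\preceq q_k^{-\gamma}$. Apply Proposition 2.1.3. ∎

### 2.4 Solution of the equation

**Theorem.** *Let $0<\gamma\le\tau'\le\tau\le1$, and suppose that $\Gamma$ has $\mathrm{Sh}(1-\tau,1-\tau')$ and $\mathrm{Sh}(-\tau',-\gamma)$. Let $m\ge1$ and $\Phi\in\mathcal B^{m+\tau}$. Then (E) holds with $\chi\in\Gamma(m+1)$ and with $\Psi\in C^{m-1+s}(I)$ for all $s<\gamma$.*

*Proof.* First let $m=1$, and put $G=D\Phi$. By Lemma 2.2.2(i) and the first shadowing property, there is $v\in\Gamma^{(0)}$ with
$$\|S(k)(G-v)\|_{L^1}\preceq q_k^{-\tau}+|I^{(k)}|\,q_k^{1-\tau'}\preceq q_k^{-\tau'}.$$
Let $F$ be $\Phi$ minus a primitive of $v$. Lemma 2.2.2(ii) gives $\mathrm{osc}_k(F)\preceq q_k^{-\tau'}$, and Lemma 2.3 concludes.

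For $m>1$ we argue by induction, as in [MMY1, §3.4]. Write $D\Phi-\chi_1=\Psi_1\circ T-\Psi_1$, and let $\Psi$ be a primitive of $\Psi_1$ on $I$. On each $I_\alpha$, the function $\Phi-\Psi\circ T+\Psi$ is a primitive of $\chi_1$. We take it as $\chi$. ∎

*Proof of the direct statements in Theorems A and B.* If $T$ is regular, Proposition 1.3(i) allows $\gamma=\tau'=\tau$. This is (1)⇒(2) in Theorem A.

In Theorem B we may assume $r=1+\tau<2$. Condition (b′) provides $\tau'$, and (c′) then provides $\gamma$. This is (1)⇒(2).

Roth type implies weak Roth type, by Proposition 1.3(ii) and (iii). If moreover $\int D\Phi=0$, the means $w_k$ lie in $\Gamma_*^{(k)}$. By Proposition 1.3(ii) we can then take $v=0$ in the proof above, so $\chi$ is piecewise constant.

In both theorems (2)⇒(3) is immediate. ∎

## 3. Necessity of the conditions

### 3.1 Smoothing a piecewise constant function

**Lemma.** *Let $l\ge0$, $u\in H^{(l)}$ and $v=S(l)^{-1}u$. There are $W\in C^2(I)$ and a Lipschitz function $\Psi$ on $I$ such that $v-W=\Psi\circ T-\Psi$ and, uniformly in $u$,*
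$$\|W\|_{C^\rho}\preceq q_l^{\rho-1}|u|\quad(0\le\rho\le2),\qquad\|S(k)W-S(l,k)u\|_\infty\preceq\frac{q_l}{q_k}|u|\quad(k\ge l).\tag{7}$$

*Proof.* Let $a_0<\dots<a_d$ be the endpoints of the intervals $I^{(l)}_\alpha$. Let $b_0<\dots<b_d$ be the endpoints of their images under $T^{(l)}$. By the Keane property these points are distinct, apart from $a_0=b_0$ and $a_d=b_d$.

We first check that they are well separated. Partition $I^{(l)}$ into the floors of the towers of $T^{(l)}$ over the intervals $I_\beta^{(l+1)}$. Each such floor lies in some $I^{(l)}_\alpha$. Each also lies in some $T^{(l)}I_\alpha^{(l)}$: either it is the image of another floor, or it is contained in $I^{(l+1)}$, and $I^{(l+1)}\subset[b_0,b_1)$ by (1). So all the $a_i$ and $b_j$ are endpoints of floors. Distinct ones are at distance at least $h=\min_\beta\lambda_\beta^{(l+1)}\succeq q_l^{-1}$.

Write $u=\Omega^{(l)}t$ with $|t|\le C|u|$. Choose a $C^2$ function $\eta$ on the closure of $I^{(l)}$ such that:

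- $\eta$ is constant near each $a_i$ and each $b_i$;
- $\eta(a_i)=\sum_{\pi_0\beta\le i}t_\beta$ and $\eta(b_i)=\sum_{\pi_1\beta\le i}t_\beta$;
- $\|D^j\eta\|_\infty\le Ch^{-j}|u|$ for $j=0,1,2$.

By the formula for $\Omega^{(l)}$, the function $f=u-(\eta\circ T^{(l)}-\eta)$ vanishes near both ends of every $I_\alpha^{(l)}$. For $x\in I^{(l)}_\alpha$ and $0\le i<Q_\alpha(l)$, put
$$W(T^ix)=\frac{f(x)}{Q_\alpha(l)},\qquad\Psi(T^ix)=\eta(x)+S_i(v-W)(x).$$

The function $W$ is $C^2$ on $I$, because it vanishes near the ends of the floors. It satisfies the first bound in (7) for $\rho=0,1,2$, hence for all $\rho\in[0,2]$ by interpolation.

We have $S(l)(v-W)=u-f=\eta\circ T^{(l)}-\eta$. Therefore $\Psi\circ T-\Psi=v-W$ on all of $I$. The function $\Psi$ is $C^2$ on each floor, and it is continuous by Lemma 2.1.1. So it is Lipschitz.

Finally, for $k\ge l$ we have $S(l,k)u-S(k)W=\eta\circ T^{(k)}-\eta$. This is bounded by $\|D\eta\|_\infty|I^{(k)}|$, which gives the second bound. ∎

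### 3.2 Consequences of solvability

**Proposition.** *Let $0<s<\tau<\tau_1<1$, and suppose that $X=X(1+\tau,s)$ has finite codimension. Then:*

(i) *$\Gamma$ has $\mathrm{Sh}(-\tau_1,-s)$ and $\mathrm{Sh}(1-\tau_1,1-s)$.*

(ii) *For $1\le i\le g$,*
$$\limsup_k\frac{\log\sigma_i(k)}{\log q_k}>\tau_1\quad\Longrightarrow\quad\liminf_k\frac{\log\sigma_i(k)}{\log q_k}\ge s .$$

*Proof.* Let $Y$ be the space of functions $\Psi\in C^s(I)$ with $\Psi(0)=0$ and $\Psi\circ T-\Psi\in C^{1+\tau}(\sqcup I_\alpha)$. It is complete for the graph norm. The bounded operator $\Psi\mapsto\Psi\circ T-\Psi$ on $Y$ is injective, because $T$ is minimal. Its range $X$ has finite codimension, so it is closed. By the open mapping theorem,
$$\|\Psi\|_{C^s}\le C\|\Psi\circ T-\Psi\|_{C^{1+\tau}}\qquad(\Psi\in Y).\tag{8}$$
The spaces $X+\Gamma^{(0)}$ and $X+\Gamma(2)$ are closed as well.

(i) Let $\mu$ be $-\tau_1$ or $1-\tau_1$. By Lemma 1.2.2 applied to $\Gamma/H$, it suffices to shadow a $\mu$-pseudo-orbit $(w_k)$ of $H$ by an orbit of $\Gamma$.

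Let $W_l$ be given by Lemma 3.1 for $u=\Delta_l$. By (7), the series $W=\sum_lW_l$ converges in $C^\rho$ for $0\le\rho<1-\mu$. By (2) and (7),
$$\|S(k)W-w_k\|_\infty\le\sum_{l\le k}\|S(k)W_l-S(l,k)\Delta_l\|_\infty+q_k\sum_{l>k}\|W_l\|_\infty\preceq q_k^\mu.\tag{9}$$
Here we used $-1<\mu<1$.

Suppose $\mu=-\tau_1$. The series converges in $C^{1+\tau}$, and its terms lie in $X+\Gamma^{(0)}$. Hence $W=v+\Psi\circ T-\Psi$ with $v\in\Gamma^{(0)}$ and $\Psi\in C^s(I)$. Then
$$\|S(k)W-S(k)v\|_\infty=\|\Psi\circ T^{(k)}-\Psi\|_\infty\preceq q_k^{-s}.$$
Together with (9), this gives $|w_k-S(k)v|\preceq q_k^{-s}$.

Suppose $\mu=1-\tau_1$. Let $P_l(x)=\int_0^xW_l$. Integrating the identity of Lemma 3.1 shows that $P_l\in X+\Gamma(2)$. The series $P=\sum P_l$ converges in $C^{1+\tau}$. Hence $P=\chi+\Psi\circ T-\Psi$ with $\chi\in\Gamma(2)$ and $\Psi\in C^s(I)$.

It follows that $\|S(k)(P-\chi)\|_\infty\preceq q_k^{-s}$. The derivative $S(k)W-S(k)D\chi$ therefore has mean of size $\preceq q_k^{1-s}$ on each $I_\alpha^{(k)}$. Together with (9), this gives $|w_k-S(k)D\chi|\preceq q_k^{1-s}$.

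(ii) By hypothesis and 1.1.3, there are infinitely many $l$ with $\sigma_{2g+1-i}(l)\le q_l^{-\tau_1}$. For such an $l$, there is an $i$-dimensional subspace $V_l\subset H^{(0)}$ on which $|S(l)v|\le q_l^{-\tau_1}|v|$.

Take $v\in V_l$ and apply Lemma 3.1 to $u=S(l)v$. Since $s<\tau<\tau_1$, we obtain
$$\|W\|_{C^{1+\tau}}\le C|v|,\qquad q_l\|W\|_\infty\le Cq_l^{-s}|v|,$$
with $C$ independent of $l$ and $v$. Normalize $\Psi(0)=0$. Then (8) gives $\|\Psi\|_{C^s}\le C|v|$.

For every $k\le l$ we have $S(k)v=S(k)W+\Psi\circ T^{(k)}-\Psi$. Hence
$$|S(k)v|\le C\big(q_k\|W\|_\infty+|I^{(k)}|^s|v|\big)\le Cq_{k-1}^{-s}|v| .$$
By the minimax principle, $\sigma_{2g+1-i}(k)\le Cq_{k-1}^{-s}$. As $l$ is arbitrarily large, this holds for all $k$. Thus $\sigma_i(k)\ge C^{-1}q_{k-1}^s$ for all $k$, and (ii) follows. ∎

### 3.3 End of the proof of Theorems A and B

Assume (3) of Theorem B. Given $\tau_1\in(0,1)$, choose $\tau\in(0,\tau_1)$. Then choose $s<\tau$ such that $X(1+\tau,s)$ has finite codimension. Proposition 3.2(i) gives (b′) and (c′).

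Assume (3) of Theorem A. Fix $i\le g$. Let $\xi^-$ and $\xi^+$ be the lower and upper limits of $\log\sigma_i(k)/\log q_k$; they lie in $[0,1]$. If $\xi^+>0$, Proposition 3.2(ii) applies with any $0<s<\tau<\tau_1<\xi^+$, and it gives $\xi^-=\xi^+$. If $\xi^+=0$, this equality is clear. The indices $i>g$ follow by symplecticity, so $T$ is regular. ∎

## 4. Symmetric interval exchange maps

In this section $T$ is symmetric. Put $\iota(x)=1-x$ and $R=\iota\circ T$. Then $R$ reflects the interior of each $I_\alpha$ about its midpoint. Outside a finite set, $TR=\iota=RT^{-1}$. We call $F$ *even* if $F\circ R=F$, and *odd* if $F\circ R=-F$.

### 4.1 Special Birkhoff sums of odd functions

**Lemma.** *Let $F$ be odd and $k\ge1$. For all but countably many $x\in I^{(k)}$,*
$$|S(k)F(x)|\le\|Z(k)\|\,\mathrm{osc}_{k-1}(F).$$

*Proof.* Let $x\in I^{(k)}_\alpha$ be a point whose orbit avoids the endpoints of the exchanged intervals. Put $N=Q_\alpha(k)$ and $y=\iota T^Nx$. Then $T^iy=RT^{N-1-i}x$. Consequently:

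- $S_NF(y)=-S_NF(x)$;
- the orbit segments of length $N$ starting at $x$ and at $y$ visit each $I_\beta$ equally often;
- $T^Ny=\iota x$.

Both $y$ and $T^Ny$ lie within $|I^{(k)}|$ of the right end of $I$. By (1), they belong to the rightmost floor of level $k-1$, say $T^mI_\beta^{(k-1)}$. Put $z=T^{-m}y$. Then $z$ and $T^Nz$ both lie in $I_\beta^{(k-1)}$. For any function $f$,
$$S_Nf(y)-S_Nf(z)=S_mf(T^Nz)-S_mf(z).$$

Taking $f=F$ gives $|S_NF(y)-S_NF(z)|\le\mathrm{osc}_{k-1}(F)$. Taking for $f$ the indicator functions of the exchanged intervals shows that the segment of $z$ has the same numbers of visits as that of $y$, hence as that of $x$.

The segments of $x$ and $z$ start and end in $I^{(k-1)}$. So they consist of complete passages through towers of level $k-1$. The vector of visits is the image under $Q(k-1)$ of the vector counting these passages. As $Q(k-1)$ is invertible, the two segments pass through each tower equally often. Each makes at most $\|Z(k)\|$ passages in all. Thus
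$$|S_NF(x)-S_NF(z)|\le\|Z(k)\|\,\mathrm{osc}_{k-1}(F).$$
Altogether, $2|S_NF(x)|\le(1+\|Z(k)\|)\,\mathrm{osc}_{k-1}(F)$. ∎

### 4.2 Proof of Theorem C

Write $\Phi=\Phi^++\Phi^-$, with $\Phi^+$ even and $\Phi^-$ odd. Both belong to $\mathrm{BV}^1=\mathcal B^2$.

*The even part.* The derivative $G=D\Phi^+$ is odd, if at each jump we give it the average of its one-sided limits. The floors are disjoint, so $\mathrm{osc}_k(G)\le\mathrm{Var}\,G$. By Lemma 4.1, $|S(k)G|\preceq1$ almost everywhere. Hence $\|S(k)G\|_{L^1}\preceq q_k^{-1}$.

Lemma 2.2.2(ii), with $\tau=\tau'=1$, gives $\mathrm{osc}_k(\Phi^+)\preceq q_k^{-1}$. By Proposition 1.3(iv), $\Gamma$ has $\mathrm{Sh}(-1)$. Lemma 2.3 then provides $\chi\in\Gamma^{(0)}$ such that $\Phi^+-\chi$ is the coboundary of a function of class $C^s$ for all $s<1$.

*The odd part.* The derivative $D\Phi^-$ has zero mean, since $D\Phi$ and $D\Phi^+$ do. By Lemma 2.2.2(i), the means of $S(k)D\Phi^-$ form a $0$-pseudo-orbit of $\Gamma_*$. Proposition 1.3(ii) then gives $\|S(k)D\Phi^-\|_{L^1}\preceq q_k^{-\theta/d}$. By Lemma 2.2.2(ii),
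$$\mathrm{osc}_k(\Phi^-)\preceq q_k^{-\theta/d}.$$

Lemma 4.1 and right continuity now give $\|S(k)\Phi^-\|_\infty\preceq q_k^{-\theta/d}$, with no correction. By Proposition 2.1.3, $\Phi^-$ is the coboundary of a function of class $C^s$ for all $s<\theta/d$.

Adding the two solutions solves (E). Finally, bounded type implies (a) and (b) [MMY1, §1.3.2]. ∎

**Question.** *Is the symmetry of $T$ needed in Theorem C?*

## Appendix A. The conditions in a concrete family

**A.1** Consider the following loops in the Rauzy diagram, based at $\begin{pmatrix}A&B&C&D\\D&C&B&A\end{pmatrix}$. Each is described by the names of its successive arrows:
$$\Lambda(n,p)=D^2C^pDA^2B^nA\quad(n,p\ge1),\qquad\Lambda_*=DB^2DCDA^3 .$$
The loops $\Lambda(n,1)$ are those of [MMY1, Appendix A]. The matrices of $\Lambda(n,p)$ and $\Lambda_*$ are
$$\begin{pmatrix}1&1&1&1\\n&n+1&0&0\\0&0&p+1&p\\n+1&n+2&2&2\end{pmatrix},\qquad\begin{pmatrix}1&1&1&1\\0&2&3&2\\0&0&2&1\\1&2&2&2\end{pmatrix}.$$
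If $\zeta$ is an eigenvalue, then $U=\zeta+\zeta^{-1}$ satisfies, respectively,
$$U^2-(n+p+5)U+np+2n+2p+6=0,\qquad U^2-7U+9=0 .$$

For a loop $\Lambda$, order the eigenvalues by decreasing modulus and put $\xi(\Lambda)=\log|\zeta_2|/\log\zeta_1$.

- For $\Lambda(n,1)$, the roots are $\frac12(n+6\pm\sqrt{n^2+4})$. So $\xi>0$, and $\xi\to0$ as $n\to\infty$.
- For $\Lambda(n,n)$, the roots are $\frac12(2n+5\pm\sqrt{4n+1})$. So $\xi\to1$ as $n\to\infty$.
- For $\Lambda_*$, the root $\frac12(7-\sqrt{13})$ lies in $(-2,2)$. So $|\zeta_2|=1$ and $\xi=0$.

**A.2** Given two of these loops, $\Lambda'$ and $\Lambda''$, follow $\Lambda'$ exactly $L_1$ times, then $\Lambda''$ exactly $L_2$ times, then $\Lambda'$ exactly $L_3$ times, and so on. Each loop takes all four names. The resulting path is therefore the path of a symmetric i.e.m. with the Keane property [Y], and this map has bounded type.

Choose each $L_i$ very large compared with the preceding ones. At the end of the $i$-th block, the matrix is a fixed matrix multiplied by a high power of the matrix of one loop. Hence both $\xi(\Lambda')$ and $\xi(\Lambda'')$ are limit points of $\log\sigma_2(k)/\log q_k$.

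**A.3** *Proof of Theorem D(1).* Take $\Lambda'=\Lambda(4,1)$ and $\Lambda''=\Lambda(N,1)$, with $N>4$ so large that $\xi(\Lambda'')<\xi(\Lambda')$. The resulting map is not regular. By the cone estimates of [MMY1, §§A.3–A.4], a concatenation of loops $\Lambda(n_i,1)$ with bounded $n_i\ge4$ defines a map of Roth type with $\dim\Gamma_s=2=g$. So the map is even of restricted Roth type. ∎

*Proof of Theorem D(3).* Given $r\in(1,2)$, take $\Lambda'=\Lambda_*$ and $\Lambda''=\Lambda(n,n)$ with $\xi(\Lambda'')>r-1$. The ratio $\log\sigma_2(k)/\log q_k$ has upper limit greater than $r-1$ and lower limit $0$. By Proposition 3.2(ii), $X(r,s)$ has infinite codimension for $0<s<r-1$. The same then holds for all larger $s$. ∎

## Appendix B. Regular maps which are not uniquely ergodic

**Proposition.** *Let $T$ be a symmetric map with $d=4$ which satisfies (a) and is not uniquely ergodic. Then $T$ is regular, with exponents $1,1,-1,-1$.*

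*Proof.* Here $g=2$ and $H=\Gamma$. Since $T$ is not uniquely ergodic, the intersection of the cones $Q(k)\mathbb R_+^4$ contains two independent vectors [MMY1, §1.3.2]. If $u$ is one of them, then $Q(k)^{-1}u$ has nonnegative entries and
$$\sum_\beta Q_\beta(k)\,(Q(k)^{-1}u)_\beta=\sum_\alpha u_\alpha .$$
By (1), $|Q(k)^{-1}u|\le Cq_{k-1}^{-1}$.

So $Q(k)^{-1}$ contracts a fixed plane by a factor $Cq_{k-1}^{-1}$. This gives
$$C^{-1}q_{k-1}\le\sigma_2(k)\le\sigma_1(k)\le Cq_k .$$
The first two exponents are therefore equal to $1$. By symplecticity the other two are equal to $-1$. ∎

Maps satisfying the hypotheses of the Proposition are constructed in [MMY1, Appendix B]. They violate (b), which implies unique ergodicity. This proves Theorem D(2).

## References

[BFT] P. Berk, K. Frączek and F. Trujillo, "On the ergodicity of anti-symmetric skew products with singularities and its applications", arXiv:2412.21067.

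[BT] P. Berk and F. Trujillo, "On the ergodicity of infinite antisymmetric extensions of symmetric IETs", arXiv:2304.01868.

[CFKU] J. Chaika, K. Frączek, A. Kanigowski and C. Ulcigrai, "Singularity of the spectrum for smooth area-preserving flows in genus two and translation surfaces well approximated by cylinders", arXiv:1912.10250.

[FGL] F. Faure, S. Gouëzel and E. Lanneau, "Ruelle spectrum of linear pseudo-Anosov maps", *J. Éc. polytech. Math.* **6** (2019) 811–877.

[FK] K. Frączek and M. Kim, "Solving the cohomological equation for locally Hamiltonian flows, part II – global obstructions", arXiv:2306.02340.

[FMM] G. Forni, S. Marmi and C. Matheus, "Cohomological equation and local conjugacy class of Diophantine interval exchange maps", arXiv:1712.02509.

[Fo1] G. Forni, "Solutions of the cohomological equation for area-preserving flows on compact surfaces of higher genus", *Ann. of Math.* **146** (1997) 295–344.

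[Fo2] G. Forni, "Sobolev regularity of solutions of the cohomological equation", *Ergod. Th. Dynam. Sys.* **41** (2021) 685–789.

[MMY1] S. Marmi, P. Moussa and J.-C. Yoccoz, "The cohomological equation for Roth-type interval exchange maps", *J. Amer. Math. Soc.* **18** (2005) 823–872; arXiv:math/0403518.

[MMY2] S. Marmi, P. Moussa and J.-C. Yoccoz, "Linearization of generalized interval exchange maps", *Ann. of Math.* **176** (2012) 1583–1646.

[MUY] S. Marmi, C. Ulcigrai and J.-C. Yoccoz, "On Roth type conditions, duality and central Birkhoff sums for i.e.m.", arXiv:1901.09191.

[MY] S. Marmi and J.-C. Yoccoz, "Hölder regularity of the solutions of the cohomological equation for Roth type interval exchange maps", *Comm. Math. Phys.* **344** (2016) 117–139; arXiv:1407.1776.

[P] O. Perron, "Die Stabilitätsfrage bei Differentialgleichungen", *Math. Z.* **32** (1930) 703–728.

[Ru] D. Ruelle, "Ergodic theory of differentiable dynamical systems", *Publ. Math. IHÉS* **50** (1979) 27–58.

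[Y] J.-C. Yoccoz, "Interval exchange maps and translation surfaces", in *Homogeneous flows, moduli spaces and arithmetic*, Clay Math. Proc. **10** (2010) 1–69.

[Z] A. Zorich, "Finite Gauss measure on the space of interval exchange transformations. Lyapunov exponents", *Ann. Inst. Fourier* **46** (1996) 325–370.
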